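\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{lem}{Lemma}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newenvironment{proof}{\textbf{Proof.}}{\hspace*{\fill}{$\Box$}\par\medskip}

\begin{document}
\title{The Teichm\"uller metric is a limit of linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a sequence of integral linear representations $\rho_N$ of the
mapping class group of a closed or punctured orientable surface, with
dimension polynomial in $N$, which recovers the action on Teichm\"uller
space in the limit. Teichm\"uller space maps equivariantly into the
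corresponding spaces of Euclidean norms, and after rescaling these maps are
asymptotically isometric on compact sets. For every pseudo-Anosov class $f$,
the $2N$th root of the spectral radius of $\rho_N(f)$ tends to the stretch
factor of $f$. We do not decide whether any one of these representations is
faithful.
\end{abstract}

\section{Introduction}

Whether mapping class groups are linear is a long standing problem. The
answer is yes for the braid groups \cite{big}, \cite{kra} and for the closed
surface of genus 2 \cite{bbud}, \cite{kork}. In genus at least 3, Button
\cite{but} ruled out every field of positive characteristic, by showing that
Bridson's obstruction \cite{bri} to a proper semisimple action on a CAT(0)
space also obstructs linearity over these fields. In characteristic zero
the problem is open; see \cite{bre} for a recent lower bound on the dimension
of a faithful representation. Here a lack of non positive curvature does not
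prevent linearity, as all graph manifold groups are now known to be linear
\cite{wise}, \cite{wy}. This leads us to ask how much of the geometry of the
mapping class group can be seen by linear representations in characteristic
zero.

Two families of representations are known to be faithful in the limit, up to
the centre. These are the (projective) quantum representations \cite{and},
\cite{fww} and the actions on the homology of finite covers \cite{kob}. Hadari
\cite{had} and Liu \cite{liu} proved that a pseudo-Anosov class has an
eigenvalue off the unit circle on the homology of some finite cover, and the
analogous statement for quantum representations is the conjecture of
\cite{amu}. However, finite covers do not in general see the stretch factor
$\lambda(f)$ of a pseudo-Anosov class $f$, even approximately. McMullen
\cite{mcm} showed that if the foliations of $f$ have an interior singularity
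of odd order, then the supremum of the spectral radii over all finite covers
is strictly less than $\lambda(f)$. The reason is that the period maps of these
covers all contract the Teichm\"uller metric by a definite amount in the
direction of the axis of $f$.

We show that this gap disappears when other linear representations are
allowed. Let $G$ be the mapping class group of a closed or punctured
orientable surface of negative Euler characteristic, and suppose that its
Teichm\"uller space $(\T,d)$ has real dimension $n>0$. We construct
representations $\rho_N:G\rightarrow GL(d_N,\Z)$ with $d_N=O(N^{n-1})$,
such that the spectral radius $r$ satisfies
\[\log r(\rho_N(f))=2N\log\lambda(f)+O_f(\log N)\]
for every pseudo-Anosov $f\in G$ (Theorem \ref{spec}). Moreover each $X\in\T$
determines, equivariantly, a Euclidean norm on $\R^{d_N}$. The distance
between the norms belonging to $X$ and $Y$, divided by $2N$, converges to
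$d(X,Y)$ (Theorem \ref{metric}). In particular the operator norms at $X$
satisfy
\[\lim_{N\rightarrow\infty}\frac{1}{2N}\log\|\rho_N(f)\|=d(X,fX)
\qquad\mbox{for all }f\in G.\]

We start from Thurston's observation that $\lambda(f)$ is, up to sign, an
eigenvalue on the homology of a double cover branched at the odd singularities
of $f$. This cover depends on $f$, so it does not give a representation of
$G$. We therefore let the branch points move freely, and take the homology of
their configuration space with coefficients in a high symmetric power of the
homology of the double cover. The Lefschetz formula expresses the trace of $f$
as a sum over fixed configurations, and in a high symmetric power the
configuration of odd singularities outweighs all of the others. Covers with
moving branch points go back to Kodaira and Parshin, and the use of twisted
homology to produce new representations is due to Lawrence \cite{law} and to
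Long and Moody \cite{long}. Twisted Lefschetz numbers are a standard way of
estimating entropy \cite{jia}, and they were applied to configuration spaces
of the disc by Jiang and Zheng \cite{jz}.

Our results fall short of linearity. They show that any mapping class which
acts non trivially on $\T$ survives in $\rho_N$ for all large $N$, but how
large $N$ must be depends on the class. We also leave open the questions in
\cite{but} on the linearity in positive characteristic of the braid groups and
of the genus 2 mapping class group.

\section{Proof}

Let $\Sigma$ be a closed connected oriented surface of genus $g$ and let $P$
be a finite set of marked points, with $n=6g-6+2|P|>0$. We write $G=G_0$ for
the mapping class group of $(\Sigma,P)$ and $\T$ for its Teichm\"uller space,
on which $G$ acts properly discontinuously by isometries. Our reference for
the following standard facts is \cite{fm}.

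Given $X\in\T$ and $f\in G$, the class $f$ contains a {\it Teichm\"uller map}
$F_0:X\rightarrow X$. Away from a finite set, this has the form
\[(u,v)\mapsto(\mu u,\mu^{-1}v),\qquad \mu=e^{d(X,fX)},\]
in the natural coordinates $u+iv$ of quadratic differentials on the source and
the target. These differentials are holomorphic apart from possible simple
poles in $P$. (If $\mu=1$ then $F_0$ is conformal.) A pseudo-Anosov class $f$
translates a geodesic of $\T$, its axis, by $\log\lambda(f)$. When $X$ is on
the axis, the two differentials coincide, $\mu=\lambda(f)$ and $F_0$ is the
pseudo-Anosov homeomorphism. The form $du$ is then defined up to sign away
from the singularities, and we call its monodromy $\chi_0$, which takes values
in $\Z/2$, the {\it orientation class}. It is non trivial around a singularity
exactly when the number of prongs is odd. By the Euler--Poincar\'e formula
there are at most
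\[M=4g-4+|P|\]
singularities outside $P$.

Choose further distinct points $x_1,\ldots,x_M$ and put
$Q_j=P\cup\{x_1,\ldots,x_j\}$. Let $G_j$ be the group of mapping classes of
$(\Sigma,Q_j)$ fixing each of $x_1,\ldots,x_j$. We have the Birman exact
sequences
\[1\rightarrow K_j\rightarrow G_j\rightarrow G_{j-1}\rightarrow 1,
\qquad K_j=\pi_1(\Sigma\setminus Q_{j-1}).\]
We fix a finite symmetric generating set for each $G_j$ and write $|\cdot|$
for word length.

Suppose that $R$ is a compact oriented surface of genus $g$ whose boundary
circles are labelled by $Q_j$, and that $F$ is an orientation preserving
homeomorphism of $R$ which preserves each circle labelled by an $x_i$. On
collapsing every boundary circle to a point, we obtain a conjugacy class $[F]$
in $G_j$. If we also mark an interior fixed point $y$ of $F$, we obtain a
conjugacy class $[F,y]$ in $G_{j+1}$. This depends only on the Nielsen fixed
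point class of $y$.

We will use the Lefschetz formula in the following form, in which traces are
extended linearly to formal sums of conjugacy classes.

\begin{prop} \label{lef}
For $1\leq j\leq M$ there is a homomorphism $L_j$ from the free abelian group
on the conjugacy classes of $G_{j-1}$ to that on the conjugacy classes of
$G_j$, and a constant $C$, such that for all $\phi\in G_{j-1}$:\\
(i) For each finite dimensional representation $U$ of $G_j$ over $\Q$,
\[\sum_i(-1)^i\tr\big(\phi\,|\,H_i(K_j;U)\big)=\tr(L_j\phi\,|\,U).\]
(ii) If $\phi\in[F]$ and every fixed point class $A$ of $F$ contains an
interior point $y_A$, then
\[L_j\phi=\sum_A\ind(F,A)\,[F,y_A].\]
(iii) $L_j\phi$ is a signed sum of at most $C^{|\phi|+1}$ conjugacy classes,
each containing an element of length at most $C(|\phi|+1)$.
\end{prop}
\begin{proof}
Let $C_*$ be a finite free resolution of $\Z$ over $\Z K_j$, obtained from a
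cell structure on an aspherical compact surface. Lift $\phi$ to $h\in G_j$ and
choose an augmentation preserving chain map $\tau$ of $C_*$ with
$\tau(\gamma x)=h\gamma h^{-1}\tau(x)$ for $\gamma\in K_j$. The action of
$\phi$ on $H_*(K_j;U)$ is induced by $\tau\otimes h$ on $C_*\otimes_{K_j}U$.
In degree $i$ this is given by a square matrix $B_i$ with entries in $\Z G_j$,
which is independent of $U$. We let $L_j\phi$ be $\sum_i(-1)^i\tr B_i$, with
every group element replaced by its conjugacy class. This is the Reidemeister
trace, or generalised Lefschetz number. It is independent of the choices made
and is unchanged on conjugating $\phi$.

Now (i) is the Hopf trace formula. Part (ii) is the theorem of Reidemeister
and Wecken that this trace is the sum of the fixed point classes, weighted by
their indices; see \cite{jia} Section 1. For (iii), choose matrices $B_i$ once
and for all for each generator of $G_{j-1}$. We can then use products of
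$|\phi|$ of these as the matrices for $\phi$, and both bounds follow on
multiplying out.
\end{proof}

Next we describe the coefficients. Let $E\subset\Sigma$ be finite. A
homomorphism $\chi:\pi_1(\Sigma\setminus E)\rightarrow\Z/2$ defines a closed
branched double cover $\Sigma_\chi$ of $\Sigma$, which consists of two copies
of $\Sigma$ if $\chi=0$. Let $H_\chi$ be the subgroup of
$H_1(\Sigma_\chi;\Z)$ on which the covering involution acts as $-1$. A
homeomorphism of $(\Sigma,E)$ taking $\chi$ to $\chi'$ has two lifts, which
differ by this involution, so it induces a map
$H_\chi\rightarrow H_{\chi'}$ that is well defined up to sign.

For $0\leq m\leq M$ and $N\geq 1$ we put
\[W_{m,N}=\bigoplus_\chi\Sym^{2N}(H_\chi\otimes\Q),\]
where the sum is over those
$\chi:\pi_1(\Sigma\setminus Q_m)\rightarrow\Z/2$ which are non trivial around
each of $x_1,\ldots,x_m$. As $2N$ is even, this is a representation of $G_m$,
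and it preserves a lattice. Consequently each of the spaces
\begin{equation} \label{iter}
H_{i_1}\big(K_1;H_{i_2}(K_2;\ldots H_{i_m}(K_m;W_{m,N})\ldots)\big)
\end{equation}
is a representation of $G$ which preserves a lattice. (For $m=0$ this just
means $W_{0,N}$.) Let $\Theta_{m,N}$ be the virtual representation given by
summing the spaces (\ref{iter}) with the signs $(-1)^{i_1+\cdots+i_m}$, and let
$\theta_{m,N}$ be its character. By Proposition \ref{lef} (i),
\begin{equation} \label{char}
\theta_{m,N}(f)=\tr(L_m\cdots L_1f\,|\,W_{m,N}).
\end{equation}

The rank of $H_\chi$ is $2g$ if $\chi=0$, and otherwise it is $2g-2+b$, where
$b\leq|P|+M$ is the number of branch points. In either case it is at most $n$.
Thus there are numbers $D_N=O(N^{n-1})$ which bound both $\dim W_{m,N}$ and the
total dimension of the spaces (\ref{iter}), for every $m\leq M$.

The next proposition is what singles out the odd singularities. It is well
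known (compare \cite{mcm}), but we include the short proof.

\begin{prop} \label{hodge}
Let $F_0:X\rightarrow X$ be a Teichm\"uller map with stretch $\mu$ as above.
Suppose that it preserves a finite set $E\supseteq P$ and a homomorphism
$\psi:\pi_1(\Sigma\setminus E)\rightarrow\Z/2$.\\
(i) Every eigenvalue of $F_0$ on $H_\psi$ has modulus at most $\mu$.\\
(ii) Suppose that $F_0$ is pseudo-Anosov, with $X$ on its axis. Then there is
an eigenvalue of modulus $\mu$ if and only if $\psi$ agrees with the
orientation class $\chi_0$ on the complement of a finite set. In this case
there is exactly one such eigenvalue, counted with algebraic multiplicity.
\end{prop}
\begin{proof}
We work dually, with the anti-invariant part of $H^1(\Sigma_\psi;\C)$. The
$L^2$ norm of a 1-form on the Riemann surface $\Sigma_\psi$ is conformally
invariant. We give a cohomology class the least norm of a closed $L^2$ form
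representing it, which is attained by the harmonic form. Let $\tilde F$ be a
lift of $F_0$ and let $\alpha=a\,du+b\,dv$ be harmonic. As $\tilde F$ is
quasiconformal, $\tilde F^*\alpha$ is a closed $L^2$ form, and
\[\|\tilde F^*\alpha\|^2=\int\big(\mu^2|a|^2+\mu^{-2}|b|^2\big)\,du\,dv
\leq\mu^2\|\alpha\|^2.\]
So $\tilde F^*$ has operator norm at most $\mu$ on cohomology, giving (i).

In (ii) we have $\mu>1$. If the class of $\alpha$ is an eigenvector whose
eigenvalue has modulus $\mu$, then equality holds above and so $b=0$. As
$a\,du$ is closed and coclosed, $a$ is locally constant. Now the
anti-invariant form $\alpha$ can be regarded as a form on $\Sigma\setminus E$
which is defined up to sign and has monodromy $\psi$, whereas $du$ has
monodromy $\chi_0$. Since the complement of a finite set in $\Sigma$ is
connected, we conclude that $\psi=\chi_0$ there and that $\alpha$ is unique up
to a scalar. There is no non trivial Jordan block for this eigenvalue, because
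the operator norm is at most $\mu$.

Conversely if $\psi=\chi_0$, then $du$ is the real part of a non zero
anti-invariant holomorphic form on $\Sigma_\psi$, and
$\tilde F^*du=\pm\mu\,du$.
\end{proof}

To evaluate (\ref{char}) we need homeomorphisms of compact surfaces which
represent the classes appearing in it. We build these from a Teichm\"uller map
$F_0$. To {\it open} a point means to replace it by its circle of tangent
directions and then to glue a collar $S^1\times[0,1]$ onto this circle. The
map $F_0$ is homogeneous in natural coordinates about every point, singular or
not, so it extends over these circles by diffeomorphisms. The same is true of
any homeomorphism at a point where it is a local diffeomorphism. We extend
over the collars as the product of the circle map with the identity.

The {\it model of level 0} is the homeomorphism obtained from $F_0$ by opening
all points of $P$. Suppose that $F:R\rightarrow R$ is a model of level $j$,
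and let $E\supseteq P$ be the set of points of the original surface $\Sigma$
that have been opened so far. Call a fixed point of $F$ {\it admissible} if it
lies in $\Sigma\setminus E$ or in the interior of one of the collars. A
{\it model of level $j+1$} is obtained by opening an admissible fixed point
$y$ and labelling the new boundary circle $x_{j+1}$. Its class in $G_{j+1}$ is
$[F,y]$.

A fixed point which is not admissible lies on a boundary circle of a collar,
so it is joined to an admissible one by an arc of fixed points. Hence every
fixed point class contains an admissible point. By Proposition \ref{lef} (ii)
and induction, if $F_0$ represents $f$ then $L_m\cdots L_1f$ is an integer
combination of classes of models of level $m$.

\begin{prop} \label{model}
Let $F$ be a model of level $m$, with $E$ as above, and let $\chi$ be one of
the homomorphisms in the definition of $W_{m,N}$ which is preserved by $F$.
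Let $\psi$ be its restriction to $\pi_1(\Sigma\setminus E)$. Then every
eigenvalue of $F$ on $H_\chi$ with modulus greater than 1 is, up to sign, an
eigenvalue of $F_0$ on $H_\psi$.
\end{prop}
\begin{proof}
After collapsing the boundary circles of $R$, the complement of
$\Sigma\setminus E$ is an invariant union $D$ of disjoint closed discs, one
for each point of $E$. It is made up of finitely many points, circles and open
collars with finitely many points removed, and on the collars $F$ is the
product of a circle homeomorphism with the identity. Circle homeomorphisms
have zero topological entropy, so $F|_D$ does too by the variational
principle.

Let $\tilde D$ be the preimage of $D$ in $\Sigma_\chi$. A finite to one
extension has the same entropy as its base \cite{bow}, so a lift of $F$ has
zero entropy on $\tilde D$. Manning's inequality \cite{man} says that the
entropy is at least the logarithm of the spectral radius on first homology.
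Hence all eigenvalues on $H_1(\tilde D)$ have modulus at most 1.

Now let $\tilde E$ be the finite preimage of $E$ in $\Sigma_\psi$. The spaces
$\Sigma_\chi\setminus\tilde D$ and $\Sigma_\psi\setminus\tilde E$ are the same
cover of $\Sigma\setminus E$, so
$H_1(\Sigma_\chi,\tilde D)\cong H_1(\Sigma_\psi,\tilde E)$. This isomorphism
and the exact sequences
\begin{gather*}
H_1(\tilde D)\rightarrow H_1(\Sigma_\chi)\rightarrow
H_1(\Sigma_\chi,\tilde D),\\
H_1(\Sigma_\psi)\rightarrow H_1(\Sigma_\psi,\tilde E)\rightarrow
H_0(\tilde E)
\end{gather*}
are equivariant under the lifts and the covering involutions. The eigenvalues
on $H_0(\tilde E)$ are roots of unity, so the result follows on taking
anti-invariant parts over $\C$.
\end{proof}

We can now estimate our characters from both sides. Fix a point $X_0\in\T$.

\begin{prop} \label{trace}
(i) There is a constant $c>0$ such that for all $m\leq M$, all $N$ and all
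$f\in G$ we have
\[|\theta_{m,N}(f)|\leq D_N\exp\big(c(|f|+1)+2N\,d(X_0,fX_0)\big).\]
(ii) If $f$ is pseudo-Anosov then there are $k\geq 1$ and $m\leq M$ such that
$\theta_{m,N}(f^k)/\lambda(f)^{2kN}$ tends to a non zero limit as
$N\rightarrow\infty$.
\end{prop}
\begin{proof}
(i) Applying Proposition \ref{lef} (iii) $m$ times, we find $c$ such that the
absolute values of the coefficients of $L_m\cdots L_1f$ sum to at most
$e^{c(|f|+1)}$. Every class with a non zero coefficient is that of a model
built from the Teichm\"uller map $X_0\rightarrow X_0$ representing $f$. Only
the summands of $W_{m,N}$ which this model preserves contribute to its trace.
By Propositions \ref{hodge} and \ref{model}, its eigenvalues on these summands
have modulus at most $e^{2Nd(X_0,fX_0)}$. Now use (\ref{char}).

(ii) Let $S$ be the set of singularities of $f$ outside $P$ which have an odd
number of prongs, and put $m=|S|$. Choose $k$ so that the pseudo-Anosov
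homeomorphism $F_0$ representing $f^k$ fixes every point of $S$ and every prong
there, and put $\mu=\lambda(f)^k$. If $y\in S$ has $p_y\geq 3$ prongs then its
fixed point index is $1-p_y\neq 0$.

As $F_0$ has only finitely many fixed points, those in $\Sigma\setminus E$ are
isolated fixed points of any model $F$ built from $F_0$. If $F$ has level $j$,
then Proposition \ref{lef} (ii) and the additivity of the index give
\[L_{j+1}[F]=\sum_{\substack{y\in\Sigma\setminus E\\ F_0(y)=y}}
\ind(F_0,y)\,[F,y]\;+\;Z,\]
where $Z$ is an integer combination of classes $[F,y]$ with $y$ inside a
collar. Using this $m$ times, we write (\ref{char}) as a finite integer
combination of terms $\tr\Sym^{2N}A$, where $A$ is the action of a model of
level $m$ on some $H_\chi$ that it preserves. Neither the coefficients nor the
matrices $A$ depend on $N$.

Every such $A$ has spectral radius at most $\mu$. If equality holds then
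$\psi=\chi_0$ by Propositions \ref{hodge} and \ref{model}. But $\chi_0$ is non
trivial around each point of $S$, whereas $\psi$ is trivial around each point
outside $E$. So $S\subseteq E\setminus P$. Each of the $m$ steps adds at most
one point to $E$, and $|S|=m$. Therefore the steps must have opened precisely
the points of $S$, in some order. The class of the model is then that of $F_0$
with the points of $S$ marked, and $\chi=\chi_0$.

There are $m!$ terms of this kind, all with coefficient
$\prod_{y\in S}(1-p_y)$, and in each of them $A$ is the action $A_0$ of $F_0$
on $H_{\chi_0}$ up to sign. Thus for some $\nu<\mu$,
\[\theta_{m,N}(f^k)=m!\prod_{y\in S}(1-p_y)\cdot\tr\Sym^{2N}A_0+O(\nu^{2N}).\]
By Proposition \ref{hodge} (ii), the eigenvalues $\mu_1,\ldots,\mu_s$ of $A_0$
can be numbered so that $\mu_1=\pm\mu$ and $|\mu_i|<\mu$ for $i>1$. The trace
of $\Sym^{2N}A_0$ is the sum of all monomials of degree $2N$ in the $\mu_i$,
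so
\[\mu^{-2N}\tr\Sym^{2N}A_0\rightarrow
\prod_{i>1}\Big(1-\frac{\mu_i}{\mu_1}\Big)^{-1},\]
which is not zero.
\end{proof}

It remains to pass from virtual representations to actual ones. Let
$\rho_{m,N}$ be the direct sum, taking each once, of those irreducible rational
representations of $G$ whose signed multiplicity as a composition factor of
$\Theta_{m,N}$ is not zero. We define
\[\rho_N=\rho_{0,N}\oplus\cdots\oplus\rho_{M,N}.\]
Subquotients of the spaces (\ref{iter}) preserve lattices, so we may regard
$\rho_N$ as a homomorphism $G\rightarrow GL(d_N,\Z)$, where
$d_N\leq(M+1)D_N=O(N^{n-1})$. We write $\|\cdot\|$ for the standard norm on
$\R^{d_N}$ and for the corresponding operator norm.

\begin{thm} \label{spec}
There are constants $C_N$, and a constant $c$ independent of $N$, such that
\begin{equation} \label{upper}
\|\rho_N(f)\|\leq C_N\exp\big(c|f|+2N\,d(X_0,fX_0)\big)
\qquad\mbox{for all }f\in G.
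\end{equation}
If $f$ is pseudo-Anosov then, as $N\rightarrow\infty$,
\[\log r(\rho_N(f))=2N\log\lambda(f)+O_f(\log N).\]
\end{thm}
\begin{proof}
It is enough to prove (\ref{upper}) for each $\rho_{m,N}$. Let $V_i$ be its
irreducible summands and $e_i\neq 0$ their multiplicities in $\Theta_{m,N}$.
As the $V_i$ are pairwise non isomorphic, the image $\mathcal A$ of $\Q G$
under $\rho_{m,N}$ is the direct product of its images on the $V_i$, and these
are simple algebras. Since we are in characteristic zero, the bilinear form
\[\beta(a,b)=\sum_ie_i\tr(ab\,|\,V_i)\]
on $\mathcal A$ is non degenerate. Choose $h_1,\ldots,h_t\in G$ whose images
span $\mathcal A$. The functionals $\beta(\,\cdot\,,\rho_{m,N}(h_l))$ then span
the dual of $\mathcal A$. Hence every matrix entry of $\rho_{m,N}(f)$ is a
linear combination of the numbers $\theta_{m,N}(fh_l)$, with coefficients that
do not depend on $f$. So (\ref{upper}) follows from Proposition \ref{trace} (i)
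and the triangle inequality.

Now let $f$ be pseudo-Anosov, so that
$d(X_0,f^jX_0)/j\rightarrow\log\lambda(f)$. On applying (\ref{upper}) to $f^j$
and taking $j$th roots, we get
\[\log r(\rho_N(f))\leq 2N\log\lambda(f)+c|f|.\]
For the lower bound, take $k$ and $m$ from Proposition \ref{trace} (ii). There
is $\kappa>0$ such that for all large $N$,
\[\kappa\,\lambda(f)^{2kN}\leq|\theta_{m,N}(f^k)|\leq D_N\,r(\rho_N(f))^k,\]
and $\log D_N=O(\log N)$.
\end{proof}

We finish by recovering the metric from these spectral radii. For norms
$\alpha,\alpha'$ on $\R^{d_N}$, put
\[\delta(\alpha,\alpha')=\sup_{v\neq 0}\log\frac{\alpha(v)}{\alpha'(v)}.\]
This satisfies the triangle inequality. Its symmetrisation is an invariant
Finsler metric on the symmetric space $GL(d_N,\R)/O(d_N)$ of Euclidean norms.
The group $G$ acts on norms by $(f\alpha)(v)=\alpha(\rho_N(f)^{-1}v)$, and
$\delta(\alpha,f\alpha)$ is the logarithm of the operator norm of $\rho_N(f)$
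with respect to $\alpha$.

\begin{thm} \label{metric}
There are $G$-equivariant maps $\Phi_N$ from $\T$ to the space of Euclidean
norms on $\R^{d_N}$ such that
\[\frac{1}{2N}\,\delta(\Phi_N(X),\Phi_N(Y))\rightarrow d(X,Y)\]
as $N\rightarrow\infty$, uniformly for $X,Y$ in any compact subset of $\T$.
\end{thm}
\begin{proof}
We adapt the extremal norms of Rota and Strang \cite{rs}. For $X\in\T$, let
$J(X)$ be the set of those $a\in G$ which minimise $d(X,aX_0)$. It is finite and
non empty, and $J(fX)=fJ(X)$. For $h\in G$ and $Y\in\T$, put
\[w(X,h)=\max_{a\in J(X)}|a^{-1}h|,\qquad
w(X,Y)=\max_{a\in J(X),\,b\in J(Y)}|a^{-1}b|.\]
Then $|w(X,h)-w(Y,h)|\leq w(X,Y)$, and $w(X,Y)$ is bounded on compact sets by
proper discontinuity. Define
\[\alpha_X(v)=\sup_{h\in G}\;
\exp\big(-c\,w(X,h)-2N\,d(X,hX_0)\big)\,\|\rho_N(h)^{-1}v\|.\]
For fixed $X$, both $w(X,h)-|h|$ and $d(X,hX_0)-d(X_0,hX_0)$ are bounded
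functions of $h$. So the supremum is finite by (\ref{upper}), and $\alpha_X$ is
a norm. It is immediate from the definition that $\alpha_{fX}=f\alpha_X$ and
that $\delta(\alpha_X,\alpha_Y)\leq 2N\,d(X,Y)+c\,w(X,Y)$.

Let $\Phi_N(X)$ be the Euclidean norm given by the ellipsoid of largest volume
in the unit ball of $\alpha_X$. By John's theorem this ellipsoid is unique, so
that $\Phi_N$ is equivariant, and
$\alpha_X\leq\Phi_N(X)\leq\sqrt{d_N}\,\alpha_X$. On writing $\delta_N(X,Y)$
for $\delta(\Phi_N(X),\Phi_N(Y))/2N$, we have
\begin{equation} \label{lip}
\delta_N(X,Y)\leq d(X,Y)+\frac{c\,w(X,Y)+\log d_N}{2N}.
\end{equation}
The last term tends to zero uniformly on compact sets.

For the reverse inequality we use the density of pseudo-Anosov axes: given
$X,Y\in\T$ and $\epsilon>0$, some pseudo-Anosov class $\phi$ has an axis
containing points $X',Y'$ which are within $\epsilon$ of $X,Y$ respectively.
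Indeed the pairs of fixed points of pseudo-Anosov classes are dense among
pairs of projective measured foliations (see \cite{mp}). Moreover the map
sending a quadratic differential to its horizontal and vertical foliations is
a homeomorphism onto the open set of filling pairs \cite{gm}. So a differential
which generates a geodesic through $X$ and $Y$ is a limit of differentials
which generate axes.

On replacing $\phi$ by a suitable positive or negative power, we may assume
that $Y'$ lies between $X'$ and $\phi X'$. Then
\[d(Y,\phi X)\leq\log\lambda(\phi)-d(X,Y)+4\epsilon.\]
An operator norm is at least the spectral radius, so
\[\frac{\log r(\rho_N(\phi))}{2N}\leq\delta_N(X,\phi X)
\leq\delta_N(X,Y)+\delta_N(Y,\phi X).\]
The left hand side tends to $\log\lambda(\phi)$ by Theorem \ref{spec}.
Applying (\ref{lip}) to the last term, we obtain
$\liminf\delta_N(X,Y)\geq d(X,Y)-4\epsilon$. Thus $\delta_N\rightarrow d$
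pointwise.

Finally, take a finite $\epsilon$-net in a given compact set. By the triangle
inequality and (\ref{lip}), moving $X$ and $Y$ to nearby points of the net
changes $\delta_N(X,Y)$ by at most $2\epsilon+o(1)$, uniformly in $X$ and $Y$.
So the convergence is uniform on this set.
\end{proof}

\begin{co}
For every $X\in\T$ and $f\in G$, the operator norms with respect to
$\Phi_N(X)$ satisfy
\[\lim_{N\rightarrow\infty}\frac{1}{2N}\log\|\rho_N(f)\|_{\Phi_N(X)}=d(X,fX).\]
In particular, if $\Sigma$ has genus at least 3 then any finite subset of $G$
is mapped injectively by $\rho_N$ for all sufficiently large $N$.
\end{co}
\begin{proof}
The limit is Theorem \ref{metric} with $Y=fX$. In genus at least 3 the action
of $G$ on $\T$ is faithful, so for each $f\neq 1$ we can choose $X$ making this
limit positive.
\end{proof}

\begin{thebibliography}{99}

\bibitem{and} J.\,E.\,Andersen,
{\it Asymptotic faithfulness of the quantum $SU(n)$ representations of the
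mapping class groups},
Ann. of Math. {\bf 163} (2006) 347--368.

\bibitem{amu} J.\,E.\,Andersen, G.\,Masbaum and K.\,Ueno,
{\it Topological quantum field theory and the Nielsen--Thurston classification
of $M(0,4)$},
Math. Proc. Cambridge Philos. Soc. {\bf 141} (2006) 477--488.

\bibitem{big} S.\,J.\,Bigelow,
{\it Braid groups are linear},
J. Amer. Math. Soc. {\bf 14} (2001) 471--486.

\bibitem{bbud} S.\,J.\,Bigelow and R.\,D.\,Budney,
{\it The mapping class group of a genus two surface is linear},
Algebr. Geom. Topol. {\bf 1} (2001) 699--708.

\bibitem{bow} R.\,Bowen,
{\it Entropy for group endomorphisms and homogeneous spaces},
Trans. Amer. Math. Soc. {\bf 153} (1971) 401--414.

\bibitem{bre} T.\,Brevidelli,
{\it On the kernels of mapping class group representations of dimension at
most $g(g-1)$}, \texttt{arXiv:2612.01997}.

\bibitem{bri} M.\,R.\,Bridson,
{\it Semisimple actions of mapping class groups on CAT(0) spaces},
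Geometry of Riemann surfaces, 1--14, London Math. Soc. Lecture Note Ser., 368,
Cambridge Univ. Press, Cambridge, 2010.

\bibitem{but} J.\,O.\,Button,
{\it Mapping class groups are not linear in positive characteristic},
\texttt{arXiv:1610.08464}.

\bibitem{fm} B.\,Farb and D.\,Margalit,
{\it A primer on mapping class groups},
Princeton Mathematical Series, 49, Princeton Univ. Press, Princeton, 2012.

\bibitem{fww} M.\,H.\,Freedman, K.\,Walker and Z.\,Wang,
{\it Quantum $SU(2)$ faithfully detects mapping class groups modulo center},
Geom. Topol. {\bf 6} (2002) 523--539.

\bibitem{gm} F.\,P.\,Gardiner and H.\,Masur,
{\it Extremal length geometry of Teichm\"uller space},
Complex Variables Theory Appl. {\bf 16} (1991) 209--237.

\bibitem{had} A.\,Hadari,
{\it Homological eigenvalues of lifts of pseudo-Anosov mapping classes to
finite covers},
Geom. Topol. {\bf 24} (2020) 1717--1750.

\bibitem{jia} B.\,Jiang,
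{\it Estimation of the number of periodic orbits},
Pacific J. Math. {\bf 172} (1996) 151--185.

\bibitem{jz} B.\,Jiang and H.\,Zheng,
{\it A trace formula for the forcing relation of braids},
Topology {\bf 47} (2008) 51--70.

\bibitem{kob} T.\,Koberda,
{\it Asymptotic linearity of the mapping class group and a homological version
of the Nielsen--Thurston classification},
Geom. Dedicata {\bf 156} (2012) 13--30.

\bibitem{kork} M.\,Korkmaz,
{\it On the linearity of certain mapping class groups},
Turkish J. Math. {\bf 24} (2000) 367--371.

\bibitem{kra} D.\,Krammer,
{\it Braid groups are linear},
Ann. of Math. {\bf 155} (2002) 131--156.

\bibitem{law} R.\,J.\,Lawrence,
{\it Homological representations of the Hecke algebra},
Comm. Math. Phys. {\bf 135} (1990) 141--191.

\bibitem{liu} Y.\,Liu,
{\it Virtual homological spectral radius of surface automorphisms},
J. Amer. Math. Soc. {\bf 33} (2020) 1167--1227.

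\bibitem{long} D.\,D.\,Long,
{\it Constructing representations of braid groups},
Comm. Anal. Geom. {\bf 2} (1994) 217--238.

\bibitem{man} A.\,Manning,
{\it Topological entropy and the first homology group},
Dynamical systems (Warwick 1974), 185--190, Lecture Notes in Math., 468,
Springer, Berlin, 1975.

\bibitem{mp} J.\,McCarthy and A.\,Papadopoulos,
{\it Dynamics on Thurston's sphere of projective measured foliations},
Comment. Math. Helv. {\bf 64} (1989) 133--166.

\bibitem{mcm} C.\,T.\,McMullen,
{\it Entropy on Riemann surfaces and the Jacobians of finite covers},
Comment. Math. Helv. {\bf 88} (2013) 953--964.

\bibitem{rs} G.-C.\,Rota and G.\,Strang,
{\it A note on the joint spectral radius},
Indag. Math. {\bf 22} (1960) 379--381.

\bibitem{wise} D.\,T.\,Wise,
{\it Linearity of graph manifold groups}, \texttt{arXiv:2610.13801}.

\bibitem{wy} X.\,Wu and S.\,Ye,
{\it 3-manifold groups are linear}, \texttt{arXiv:2610.17608}.

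\end{thebibliography}
\end{document}
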